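\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

\title{The dimension of the outer boundary of\\ super-Brownian motion}
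\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\cR$ be the range of super-Brownian motion in $\R^d$ with branching mechanism $\lambda^{1+\beta}$, where $0<\beta\le1$ and $2\le d<2+2/\beta$. We prove that there is a constant $D$ such that, almost surely, the boundary of every component of $\R^d\setminus\cR$ has Hausdorff dimension $D$ in every open set that it meets. This applies in particular to the outer boundary. The constant is given by a disconnection exponent, and it satisfies
\[
d-1<D<d+\frac2\beta-p
\]
with an explicit $p$. For $\beta=1$ the right-hand side is the known dimension of the whole boundary $\partial\cR$. Hence the outer boundary is fractal, but strictly thinner than $\partial\cR$. The inequality $D>d-1$ rests on a deterministic theorem about separating sets, which we derive from Gaussian isoperimetry.
\end{abstract}

{\small\noindent\textbf{AMS 2020 subject classification:} 60J68; 60G17; 28A78.\\
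\textbf{Key words and phrases:} super-Brownian motion; stable branching; outer boundary; disconnection exponent; Hausdorff dimension; Gaussian isoperimetry.}

\section{Introduction}

Super-Brownian motion is the continuum model of a population whose members diffuse and reproduce critically. The set of places that the population ever visits is called its range. In low dimensions the range has interior points, and its boundary is the interface between visited and unvisited sites. This paper is about the part of that interface which can be reached from outside.

Fix $0<\beta\le1$. Under $\mathbb P_\nu$, let $X=(X_t,t\ge0)$ be the super-Brownian motion in $\R^d$ started from the finite measure $\nu$, with branching mechanism $\lambda^{1+\beta}$. Its law is determined by
\[
\mathbb E_\nu\big[e^{-X_t(\phi)}\big]=e^{-\nu(V_t)},\qquad
\frac{\partial V_t}{\partial t}=\frac12\Delta V_t-V_t^{1+\beta},\qquad V_0=\phi\ge0 .
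\]
The range $\cR$ is the closed support of the occupation measure $\int_0^\infty X_t\,\dd t$. When $d<2+2/\beta$ this measure has a density, the total local time \cite{Fl88}. Under $\mathbb P_{\delta_0}$ the range is compact and connected.

In one dimension the boundary is well understood. The local time is positive exactly on a bounded open interval, and it vanishes to order $1+2/\beta$ at the two endpoints. For $\beta=1$ this is due to Mytnik and Perkins \cite{MP19} and Hong \cite{Ho19}, and for $\beta<1$ to Hong, Yang and Zhang \cite{HYZ26}.

In higher dimensions the boundary is fractal, as Benjamini observed in simulations (see \cite{MP19}). Let $p$ be the positive root of
\begin{equation}\label{p}
p\,(p+2-d)=\Big(2+\frac2\beta\Big)\Big(2+\frac2\beta-d\Big).
\end{equation}
For $\beta=1$ this exponent was found by Abraham and Werner \cite{AW97} in their study of the probability of avoiding a point; see \cite{Le26} for the avoidance problem on the lattice. Mytnik and Perkins \cite{MP19} and Hong, Mytnik and Perkins \cite{HMP20} proved that, for $\beta=1$,
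\begin{equation}\label{df}
\dim\partial\cR=d+2-p=
\begin{cases}
4-2\sqrt2\approx1.17,&d=2,\\
(9-\sqrt{17})/2\approx2.44,&d=3,
\end{cases}
\end{equation}
and the latter authors showed that this holds in every open set meeting $\partial\cR$. Here and below $\dim$ is Hausdorff dimension. Hong \cite{Ho20} constructed a natural measure on $\partial\cR$.

The set $\partial\cR$ includes the rims of all the holes in the range, together with their accumulation points. The contour seen in a picture of the range is the \emph{outer boundary} $\partial U_\infty$, where $U_\infty$ is the unbounded component of $\R^d\setminus\cR$. Formula \eqref{df} gives only an upper bound for its dimension. The methods behind \eqref{df} use the fact that avoiding a point or a ball is described by the equation $\frac12\Delta u=u^{1+\beta}$, and no such description is available for connection to infinity. To our knowledge it was not known whether the outer boundary has dimension $d-1$, the dimension \eqref{df}, or something in between, nor whether its dimension is deterministic.

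For planar Brownian motion, the corresponding set is the frontier. Bishop, Jones, Pemantle and Peres \cite{BJPP97} proved that its dimension exceeds $1$. Lawler \cite{La96} expressed the dimension through a disconnection exponent, and conformal invariance later gave the value $4/3$ \cite{LSW01}. We prove the analogues of the first two results for super-Brownian motion, for quadratic and stable branching, in every dimension $d\ge2$ in which there is a local time.

From now on we assume that
\[
0<\beta\le1,\qquad 2\le d<2+\frac2\beta .
\]

\begin{theorem}\label{main}
There is a constant $D=D(d,\beta)$ for which the following holds $\mathbb P_{\delta_0}$-almost surely. For every connected component $U$ of $\R^d\setminus\cR$ and every open set $O$ that meets $\partial U$,
\[
\dim(\partial U\cap O)=D .
\]
If $0\notin\overline O$, the Minkowski dimension of $\partial U\cap O$ is also $D$.
\end{theorem}

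\begin{theorem}\label{strict}
We have $\displaystyle d-1<D<d+\frac2\beta-p$.
\end{theorem}

In the quadratic case, comparison with \eqref{df} shows that most of $\partial\cR$ lies on the boundary of no component.

\begin{corollary}\label{quadratic}
Let $\beta=1$. Then $1<D<4-2\sqrt2$ if $d=2$, and $2<D<(9-\sqrt{17})/2$ if $d=3$. Almost surely, every open set $O$ that meets $\partial\cR$ meets infinitely many components of $\R^d\setminus\cR$. Moreover, $\partial\cR\cap O$ still has dimension $d+2-p$ after the boundaries of all components are removed.
\end{corollary}

The same results hold for a single cluster. Let $\N_0$ be the canonical measure, and let $B(x,r)$ and $\bar B(x,r)$ denote open and closed balls.

\begin{theorem}\label{canonical}
Theorem \ref{main} holds $\N_0$-almost everywhere, with the same constant $D$. For every $x\ne0$,
\begin{equation}\label{onepoint}
\N_0\big(\partial U_\infty\cap B(x,\eps)\ne\emptyset\big)=\eps^{\,d-D+o(1)}\qquad\text{as }\eps\downarrow0 .
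\end{equation}
\end{theorem}

We will define a disconnection exponent $\xi$ and show that $D=d+2/\beta-\xi$. Theorem \ref{strict} then reads
\[
p<\xi<1+\frac2\beta .
\]
When $d=1$, equation \eqref{p} gives $p=1+2/\beta$, so the two bounds coincide. We do not determine the numerical value of $\xi$. For $\beta<1$ we use $d+2/\beta-p$ only as an upper bound, and we make no claim about $\dim\partial\cR$.

The proof of $D>d-1$ uses a deterministic result.

\begin{definition}
A Borel set $U\subset\R^d$ is \emph{$\delta$-flat at $(x,r)$} if there is a half-space $H$ with $x\in\partial H$ and $\Leb((U\triangle H)\cap B(x,r))\le\delta r^d$. It is \emph{mostly flat at $x$} if, for every $\delta>0$,
\[
\limsup_{T\to\infty}\frac1T\Leb\big\{v\in[0,T]:U\text{ is $\delta$-flat at }(x,2^{-v})\big\}=1 .
\]
\end{definition}

\begin{theorem}\label{flat}
Let $U\subset\R^d$ be a Borel set such that $U$ and its complement have positive Lebesgue measure. If $\dim\partial U\le d-1$, then the set of points of $\partial U$ at which $U$ is mostly flat has dimension at least $d-1$.
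\end{theorem}

Related results for planar continua \cite{BJ97,GJM12}, and the argument of \cite{BJPP97}, are based on Jones's traveling salesman theorem. David \cite{Da04} treated higher-dimensional sets that are non-flat at every point and scale. A random surface is nearly flat at some points and scales, so we need a statement that allows exceptions. Our proof runs a diffusion that is attracted to $\partial U$. Its drift is built from the function $\Phi^{-1}(P_s\one_U)$, where $P_s$ is the heat semigroup and $\Phi$ the normal distribution function. This function is familiar from the semigroup and martingale proofs of Gaussian isoperimetry \cite{BL96,BM00,El15}.

The other main step is a separation estimate, in the spirit of \cite{La96}. Along a line of descent, the range contains a solid ball around the current position at most scales. A path to infinity must avoid these balls, so we can reroute the line of descent inside them without blocking the path. The final passage from positive probability to probability one adapts the shrinking-ball argument of \cite{HMP20}.

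The paper is organized as follows. Section 2 recalls exit measures and the spine decomposition, and gives the probability that a point is interior to the range. Section 3 defines $\xi$ and proves the upper bound on the dimension. Section 4 proves Theorems \ref{strict} and \ref{flat}. Section 5 establishes the separation estimate and the lower bound with positive probability. Section 6 completes the proofs under $\mathbb P_{\delta_0}$ and $\N_0$.

\section{Preliminaries}

Throughout we put $a=2/\beta$, so that $a>d-2$. The letters $c$ and $C$ denote positive constants that may change from line to line. A set is \emph{vacant} if it does not meet the range.

\subsection{Canonical measure and exit measures}

We use the L\'evy snake \cite[Chapter 4]{DuL02}, which is the Brownian snake \cite{Le99} when $\beta=1$, and we describe it in the language of trees. Under the $\sigma$-finite measure $\N_y$ we have a compact rooted real tree $\cT$ with a mass measure of full support. Each vertex has a position in $\R^d$, which depends continuously on the vertex, and the root is at $y$. The range $\cR=\cR(\cT)$ is the set of positions. Under $\mathbb P_{m\delta_y}$ the range is the union of the ranges of the trees in a Poisson measure with intensity $m\N_y$.

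These measures are covariant under isometries of $\R^d$. They satisfy the scaling relation
\begin{equation}\label{scaling}
\N_{\lambda y}(\cR\in\lambda\cA)=\lambda^{-a}\,\N_y(\cR\in\cA),
\end{equation}
and, with a finite constant $C$,
\begin{equation}\label{KO}
\N_y\big(\cR\not\subset B(y,r)\big)=Cr^{-a}.
\end{equation}

Let $G\ni y$ be an open ball or the exterior of a closed ball. Stopping every line of descent when it first leaves $G$ gives the \emph{stopped tree}. The subtrees $\cT^i$ that have been cut off are the \emph{excursions}; their roots are at points $z_i\in\partial G$. The exit measure $\cZ$ is a finite measure on $\cR\cap\partial G$ determined by the stopped tree. We use the following standard facts; see \cite[Section 4.3]{DuL02} and \cite[Chapter V]{Le99}.

\begin{itemize}
\item The total mass $\cZ(1)$ is the limit in measure, as $h\downarrow0$, of $h^{-1}$ times the mass of the vertices at distance less than $h$ from the root of their excursion. In particular, deleting a subtree can only decrease it, and it has a version that is jointly measurable in the center and radius of the ball. It is multiplied by $\lambda^a$ under the dilation in \eqref{scaling}.
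\item $\N_y(\cZ(1))$ is the probability that Brownian motion from $y$ leaves $G$.
\item For continuous $f\ge0$ on $\partial G$, the function $\N_y(1-e^{-\cZ(f)})$ solves $\frac12\Delta u=u^{1+\beta}$ in $G$ with boundary values $f$.
\end{itemize}

The \emph{special Markov property} \cite[Section 3]{RiR24} states that, given the stopped tree, the excursions are grafted on it according to a Poisson measure, and that the pairs $(z_i,\cT^i)$ have intensity $\cZ(\dd z)\N_z(\dd\cT)$. The same holds under $\mathbb P_{m\delta_y}$. Mecke's formula for this Poisson measure gives, for nonnegative $F_1$ and $F_2$,
\begin{equation}\label{Mecke}
\N_y\Big[\sum_iF_1(z_i,\cT\setminus\cT^i)\,F_2(\cT^i)\Big]
=\N_y\Big[\int\cZ(\dd z)\,F_1(z,\cT)\,\N_z(F_2)\Big].
\end{equation}
Here $\cT\setminus\cT^i$ is the tree with the excursion $\cT^i$ deleted and its root kept.

\subsection{The spine}

A \emph{bush} is a collection of trees with a common root. For $\beta=1$, let $\Q_y=2\N_y$. For $\beta<1$, let $\Q_y=\int\Pi(\dd m)\,\mathbb P_{m\delta_y}$, where $\int(1-e^{-\lambda m})\Pi(\dd m)=(1+\beta)\lambda^\beta$. In both cases
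\begin{equation}\label{bush}
\Q_y(\text{some tree of the bush belongs to }\cA)=(1+\beta)\,\N_y(\cA)^\beta .
\end{equation}

Under $\bP_y$, let $W$ be a Brownian motion from $y$, called the \emph{spine}. Given $W$, bushes are born along it according to a Poisson measure with intensity $\dd t\,\Q_{W_t}$. Let $\cS_{[s,t]}$ be the union of $W[s,t]$ and the ranges of the bushes born during $[s,t]$, and put $\cS_t=\cS_{[0,t]}$. These sets are compact. The model has the strong Markov property, and it is invariant under isometries and Brownian scaling.

Let $\tau$ be the exit time of $W$ from $G$. The Palm formula for the exit measure reads
\begin{equation}\label{Palm}
\N_y\Big[\int\cZ(\dd z)\,F\big(z,\cR,\cZ(1)\big)\Big]
=\bE_y\big[F(W_\tau,\cS_\tau,\cZ^*);\ \tau<\infty\big],
\end{equation}
where $\cZ^*$ is the total exit mass of the trees born before $\tau$. This is the usual spine decomposition; see \cite[Chapter 4]{DuL02} and \cite{RiR24}. In terms of Laplace functionals of the exit measure and the occupation measure, it is the Feynman--Kac formula for the derivative of the log-Laplace equation with respect to the boundary values.

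We will often use the following consequence of \eqref{KO} and \eqref{bush}. If $W[0,t]$ lies in an open set $O$, then the bushes that leave $O$ have finite total intensity. Hence, given $W$, we have $\cS_t\subset O$ with positive probability.

A family $\cA$ of compact sets is \emph{decreasing} if it contains all compact subsets of its members.

\begin{lemma}\label{onespine}
Let $\cA$ be measurable and decreasing, let $|x|>\eps$, and let $\tau$ be the hitting time of $\bar B(x,\eps)$. Then
\[
\N_0\big(\cR\cap\bar B(x,\eps/2)\ne\emptyset,\ \cR\in\cA\big)\le C\eps^{-a}\,\bP_0(\tau<\infty,\ \cS_\tau\in\cA).
\]
\end{lemma}

\begin{proof}
Let $G$ be the exterior of $\bar B(x,\eps)$. On the event in question some excursion $\cT^i$ hits $\bar B(x,\eps/2)$, and $\cR(\cT\setminus\cT^i)\in\cA$. Apply \eqref{Mecke}, \eqref{KO} and \eqref{Palm}.
\end{proof}

\subsection{Interior points of the range}

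\begin{lemma}\label{interior}
Let $A^\beta=a(a+2-d)/2$ and $A_1^\beta=a(a+1)/2$.
\begin{itemize}
\item[\rm(a)] For $y\ne0$, we have $\N_y(0\in\inte\cR)=\N_y(0\in\cR)=A|y|^{-a}$.
\item[\rm(b)] Let $H=\{w:w_1<0\}$. Then $\N_y(\Leb(\cR\cap H)>0)$ is at least $A_1y_1^{-a}$ if $y_1>0$, and is infinite if $y_1<0$.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{Step 1.} We show that $\N_y(0\in\inte\cR)>0$. Write $Y(x,r)$ for the exit mass from the exterior of $\bar B(x,r)$. If $|z-x|=1$, $|x'-x|\le1/2$ and $\lambda\le1/4$, then $\N_z(Y(x',\lambda))\ge(2\lambda/3)^{d-2}$. Since $d-2<a$, we can fix $\lambda$ so that this is at least $8\lambda^a$. By Dini's theorem there is $t>0$ such that
\[
\N_z\big(1-e^{-tY(x',\lambda)}\big)\ge4t\lambda^a
\]
for all such $z$ and $x'$. The special Markov property, scaling and Chebyshev's inequality now give, for $|x'-x|\le r/2$ and $k>0$,
\begin{equation}\label{grow}
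\mathbb P\big(Y(x,r)\ge kr^a,\ Y(x',\lambda r)<2k(\lambda r)^a\big)\le e^{-2t\lambda^ak}.
\end{equation}
We use this for $\mathbb P=\mathbb P_{m\delta_y}$ with $|y|=1$, and with the convention $Y(0,1)=m$.

Let $N_0=\{0\}$. For $j\ge1$, let $N_j\subset\bar B(0,1/4)$ be a $\lambda^j/2$-net of that ball with at most $C\lambda^{-jd}$ points. By \eqref{grow}, with probability at least
\[
1-C\sum_{j\ge0}\lambda^{-(j+1)d}\exp(-2t\lambda^a2^jm),
\]
we have $Y(x,\lambda^j)\ge2^jm\lambda^{ja}$ for all $j$ and all $x\in N_j$. This probability is positive for large $m$, and on this event the closed set $\cR$ contains $\bar B(0,1/4)$. Only finitely many trees hit that ball, so one of them has a range with nonempty interior. Thus $\N_0(\inte\cR\ne\emptyset)>0$. By Fubini's theorem, \eqref{scaling} and \eqref{KO},
\[
v(y):=\N_y(0\in\inte\cR)=c|y|^{-a}\quad\text{with }0<c<\infty .
\]

\textbf{Step 2.} Let $G$ be a ball whose closure does not contain $0$. If $0$ is interior to the range of some excursion, then $0\in\inte\cR$. Hence $v(y)\ge\tilde v(y):=\N_y(1-e^{-\cZ(v)})$ in $G$. If $c<A$, then $\frac12\Delta v>v^{1+\beta}$, and the maximum principle gives $v\le\tilde v$. Then $v=\tilde v$ would solve the equation, a contradiction. So $c\ge A$.

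For $\N_y(0\in\cR)$ the inequality $v\ge\tilde v$ is an equality. This function is therefore a positive multiple of $|y|^{-a}$ that solves the equation, so it equals $A|y|^{-a}$. This proves (a).

By (a), the function in (b) is at least $A|y-w|^{-a}$ for every $w\in H$. It is thus infinite on $H$, and on $\{y_1>0\}$ it is a positive multiple of $y_1^{-a}$. Since $A_1y_1^{-a}$ solves the equation, the same comparison applies.
\end{proof}

By \eqref{bush}, bushes born at $y$ that hit $0$ appear at rate $\kappa|y|^{-2}$, where
\begin{equation}\label{kappa}
\kappa=(1+\beta)A^\beta=\tfrac12(a+2)(a+2-d)=\tfrac12\,p(p+2-d).
\end{equation}
All of them, apart from a null set, cover a neighborhood of $0$. Note also that $p>a$.

\section{Upper bound of the dimension}

Let $\tau_r$ be the first time at which $|W|=r$. We say that a compact set \emph{leaves $[r,R]$ open} if some path from $\{|w|=r\}$ to $\{|w|=R\}$ avoids it. This is a decreasing property. For $|y|=1$ and $0<\eps<1$, put
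\[
\pi(\eps)=\bP_y\big(\tau_\eps<\infty,\ \cS_{\tau_\eps}\text{ leaves }[\eps,1]\text{ open}\big).
\]
The function $\pi$ is nondecreasing. The strong Markov property at $\tau_\eps$ and scaling give $\pi(\eps\eps')\le\pi(\eps)\pi(\eps')$. By Fekete's lemma, the \emph{disconnection exponent}
\[
\xi=\lim_{\eps\downarrow0}\frac{\log\pi(\eps)}{\log\eps}\in[0,\infty]
\]
exists, and $\pi(\eps)\ge\eps^\xi$ for all $\eps$. We define
\[
D=d+a-\xi .
\]

\begin{proposition}\label{upper}
Both $\N_0$-a.e.\ and $\mathbb P_{\delta_0}$-a.s., for every component $U$ of $\R^d\setminus\cR$ and every $\eta>0$, the upper Minkowski dimension of $\partial U\setminus B(0,\eta)$ is at most $\max(D,0)$. Moreover, for $x\ne0$ and $\xi'<\xi$,
\[
\N_0\big(\partial U_\infty\cap B(x,\eps)\ne\emptyset\big)=O(\eps^{\xi'-a}).
\]
\end{proposition}

\begin{proof}
Let $\eps<\eta\le|x|$. Suppose that $\bar B(x,\eps/2)$ meets the boundary of a component of diameter greater than $2\eta$. Then $\cR$ hits $\bar B(x,\eps/2)$, and $\cR-x$ leaves $[\eps,\eta]$ open. Apply Lemma \ref{onespine}, and then the strong Markov property at the time when the spine hits $\bar B(x,\eta)$. The event has $\N_0$-measure at most
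\[
C\eps^{-a}\pi(\eps/\eta)=O(\eps^{\xi'-a}).
\]
This gives the second claim. For the first claim under $\N_0$, cover $\{\eta\le|x|\le1/\eta\}$ by $O(\eps^{-d})$ such balls and use the Borel--Cantelli lemma along $\eps=2^{-n}$. Then let $\eta\downarrow0$ along a sequence.

Under $\mathbb P_{\delta_0}$, only finitely many trees leave $B(0,\eta)$. A point of $\partial U\setminus B(0,\eta)$ lies in the range $\cR'$ of one of them. It then lies on the boundary of the component of $\R^d\setminus\cR'$ that contains $U$.
\end{proof}

\section{Proofs of Theorems \ref{strict} and \ref{flat}}

\subsection{The inequality $\xi>p$}

A bush can block the path by surrounding the origin without hitting it. We show that this raises the blocking rate strictly above $\kappa|y|^{-2}$.

Let $\Sigma$ be the event that $\cR$ contains a sphere centered at $0$. We claim that
\begin{equation}\label{hole}
\N_y(\Sigma,\ 0\notin\cR)>0\qquad\text{for }|y|=1 .
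\end{equation}
Fix $x$ with $|x|=3$, and let $\tau$ be the hitting time of $\bar B(x,1)$. With positive probability, $\tau<\infty$, and before $\tau$ the spine avoids $\bar B(0,1/2)$ and comes within distance less than $1/4$ of every point of the unit sphere. Condition on such a spine.

If $|w|=1$ and $|y'-w|<1/4$, then $|y'-w|<|y'|$. By Lemma \ref{interior} and \eqref{bush}, the bushes at $y'$ that cover a neighborhood of $w$ and miss $0$ have positive $\Q_{y'}$-measure. By compactness, the unit sphere is therefore covered by finitely many balls, each of which is covered by a positive intensity of bushes that miss $0$. The bushes that hit $0$ have finite total intensity. So with positive probability $\cS_\tau$ contains the unit sphere and misses $0$. Now \eqref{hole} follows from \eqref{Palm}.

Since $\{0\in\inte\cR\}\subset\Sigma$, we get $\N_y(\Sigma)>A$ for $|y|=1$. By scaling, there are $K<\infty$ and $\kappa'>\kappa$ with the following property. For every $y\ne0$, bushes born at $y$ that contain a sphere centered at $0$, of radius between $|y|/K$ and $K|y|$, appear at rate at least $\kappa'|y|^{-2}$. Put $k(y)=\kappa'|y|^{-2}\one_{\{|y|<1/K\}}$. Then, for small $\eps$,
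\[
\pi(\eps)\le m_\eps:=\bE_y\Big[\exp\Big(-\int_0^{\tau_{K\eps}}k(W_t)\,\dd t\Big);\ \tau_{K\eps}<\infty\Big],\qquad|y|=\frac1{2K}.
\]
Define $p'>p$ by $p'(p'+2-d)=2\kappa'$. The process $|W_t|^{-p'}\exp(-\int_0^tk(W_s)\,\dd s)$ is a local martingale up to $\tau_{K\eps}\wedge\tau_{1/K}$. Splitting according to which of these two times comes first gives
\[
m_\eps\le(2K^2\eps)^{p'}+\vartheta\,m_\eps,\qquad
\vartheta=\bE_y\Big[\exp\Big(-\int_0^{\tau_{1/K}}k(W_t)\,\dd t\Big)\Big]<1 .
\]
Hence $\pi(\eps)\le C\eps^{p'}$, and $\xi\ge p'>p$. \qed

\subsection{Proof of Theorem \ref{flat}}

\textbf{Step 1. A Gaussian identity.} Let $N$ be a standard Gaussian vector in $\R^d$, and let $\varphi=\Phi'$. For $s>0$ put
\[
u(s,y)=P(y+\sqrt s\,N\in U)\in(0,1),\qquad g=\Phi^{-1}(u).
\]
The heat equation for $u$ becomes
\begin{equation}\label{geq}
\partial_sg=\tfrac12\Delta g-\tfrac12\,g\,|\nabla g|^2 .
\end{equation}
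For a unit vector $\theta$, let $H=\{w:(w-y)\cdot\theta>-\sqrt s\,g(s,y)\}$. The point $y+\sqrt s\,N$ lies in $H$ and in $U$ with the same probability. Moreover,
\[
E[N\cdot\theta;\ y+\sqrt s\,N\in H]=\varphi(g),\qquad
E[N\cdot\theta;\ y+\sqrt s\,N\in U]=\varphi(g)\sqrt s\;\theta\cdot\nabla g .
\]
The quantity $N\cdot\theta+g$ is positive exactly when $y+\sqrt s\,N\in H$. Subtracting the two identities therefore gives
\begin{equation}\label{deficit}
E\big[\,|N\cdot\theta+g|;\ y+\sqrt s\,N\in U\triangle H\big]=\varphi(g)\big(1-\sqrt s\;\theta\cdot\nabla g\big).
\end{equation}
In particular, $\sqrt s\,|\nabla g|\le1$.

\medskip\noindent
\textbf{Step 2. A diffusion attracted to $\partial U$.} Let $W$ be a Brownian motion, and let $Z$ solve
\[
\dd Z_t=\dd W_t-(g\nabla g)(1-t,Z_t)\,\dd t,\qquad Z_0=0,\quad0\le t<1 .
\]
On each compact subinterval of $[0,1)$ the drift is smooth and has linear growth. So $Z$ is well defined, and Girsanov's theorem applies. By It\^o's formula and \eqref{geq}, the process $g_t=g(1-t,Z_t)$ satisfies
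\begin{equation}\label{OU}
\dd g_t=\nabla g\cdot\dd W_t-\tfrac12\,g_t|\nabla g|^2\,\dd t .
\end{equation}
If instead $Z$ is a Brownian motion, then $\dd(g_t^2/2)=g_t\nabla g\cdot\dd Z_t+\frac12(g_t^2+1)|\nabla g|^2\,\dd t$. It follows that the density of the law of $Z$ on $[0,t]$ with respect to Wiener measure is
\begin{equation}\label{density}
\exp\Big(\frac{g_0^2-g_t^2}2+\frac12\int_0^t|\nabla g|^2\,\dd t'\Big).
\end{equation}

We pass to the logarithmic time $v$ given by $t(v)=1-4^{-v}$, and put
\[
G_v=g_{t(v)},\qquad\rho_v=4^{-v}\,|\nabla g(4^{-v},Z_{t(v)})|^2\in[0,1].
\]
By \eqref{OU}, $G_v$ is an Ornstein--Uhlenbeck process with standard normal invariant law, evaluated at time $(\log4)\int_0^v\rho_{v'}\,\dd v'\le v\log4$. Hence, almost surely,
\begin{equation}\label{Gbounds}
|G_v|\le\sqrt v\ \text{ for large }v,\qquad\limsup_{T\to\infty}\frac1T\int_0^TG_v^2\rho_v\,\dd v\le1 .
\end{equation}
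Therefore $Z_1=\lim_{t\uparrow1}Z_t$ exists, and
\[
\Delta_v:=2^v|Z_1-Z_{t(v)}|\le2^v|W_1-W_{t(v)}|+C\int_v^\infty2^{v-v'}|G_{v'}|\sqrt{\rho_{v'}}\,\dd v' .
\]
The first term on the right is the norm of a stationary Ornstein--Uhlenbeck process. For the second we use \eqref{Gbounds} and the Cauchy--Schwarz inequality. We obtain, almost surely,
\begin{equation}\label{Dbounds}
\Delta_v\le v\ \text{ for large }v,\qquad\limsup_{T\to\infty}\frac1T\int_0^T\Delta_v^2\,\dd v\le C .
\end{equation}
If $Z_1\notin\partial U$, then the Gaussian tail bound gives $|G_v|\ge c2^v$ for large $v$, which contradicts \eqref{Gbounds}. So $Z_1\in\partial U$ almost surely.

\medskip\noindent
\textbf{Step 3. The dimension of the law of $Z_1$.} For $0<\alpha\le1$, let $E_{\alpha,n_0}$ be the event that $\int_0^n\rho_v\,\dd v\le\alpha n$ and $\Delta_n\le n$ for all integers $n\ge n_0$. The density \eqref{density} at time $t(n)$ is at most $C2^{\int_0^n\rho_v\dd v}$. So for $n\ge n_0$ and every $x$,
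\[
P\big(E_{\alpha,n_0},\ Z_1\in B(x,2^{-n})\big)\le C\,2^{\alpha n}\big((n+1)2^{-n}\big)^d .
\]
By the mass distribution principle, any set that contains $Z_1$ almost surely has dimension at least $d-\alpha$, provided that $P(E_{\alpha,n_0})>0$ for some $n_0$.

This always applies with $\alpha=1$. It therefore suffices to show that $U$ is almost surely mostly flat at $Z_1$. Since $\dim\partial U\le d-1$, we must have $P(E_{\alpha,n_0})=0$ for all $\alpha<1$ and all $n_0$. Thus
\begin{equation}\label{rho}
\limsup_{T\to\infty}\frac1T\int_0^T\rho_v\,\dd v=1\qquad\text{almost surely.}
\end{equation}

\medskip\noindent
\textbf{Step 4. Flatness.} Fix $\delta>0$ and $L\ge1$. We claim that there are $L'\ge L$ and $0<\eta<1/2$ such that $U$ is $\delta$-flat at $(Z_1,L'2^{-v})$ whenever
\begin{equation}\label{goodv}
|G_v|\le L,\qquad\Delta_v\le L,\qquad\rho_v\ge1-\eta .
\end{equation}
Put $r=2^{-v}$. Use \eqref{deficit} with $s=r^2$, $y=Z_{t(v)}$ and $\theta=\nabla g/|\nabla g|$; its right-hand side is at most $\eta$. The slab $\{|(w-Z_1)\cdot\theta|\le3Lr\}$ meets $B(Z_1,L'r)$ in volume at most $CL(L')^{d-1}r^d$. This is less than $\frac\delta2(L'r)^d$ for large $L'$.

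Outside the slab, $H$ agrees with $\{(w-Z_1)\cdot\theta>0\}$, and the weight $|N\cdot\theta+g|$ in \eqref{deficit} is at least $1$. The density of $y+rN$ on $B(Z_1,L'r)$ is at least $c(L')r^{-d}$. So the part of $(U\triangle H)\cap B(Z_1,L'r)$ outside the slab has volume at most $\eta r^d/c(L')$. Taking $\eta$ small proves the claim.

By \eqref{Gbounds}, \eqref{Dbounds} and \eqref{rho}, the set of $v$ that satisfy \eqref{goodv} has upper density at least $1-C/L^2$. Since $L$ and $\delta$ are arbitrary, $U$ is mostly flat at $Z_1$. \qed

\subsection{The inequality $\xi<1+a$}

For a unit vector $\theta$, let $H_\theta=\{w:w\cdot\theta>0\}$. A compact set $S$ is \emph{$\delta$-thin at $(x,r)$} if
\[
\Leb\big(S\cap(x+H_\theta)\cap B(x,r)\big)\le\delta r^d\quad\text{for some }\theta .
\]
This is a decreasing property.

\begin{lemma}\label{thin}
There are $\eps_1,\delta\in(0,1)$ such that, for $|y|=1$,
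\[
\bP_y\big(\tau_{\eps_1}<\infty,\ \cS_{\tau_{\eps_1}}\text{ is $\delta$-thin at }(0,1)\big)\le\tfrac14\,\eps_1^{\,a+4/3}.
\]
\end{lemma}

\begin{proof}
We first treat a fixed half-space, say $H=\{w_1<0\}$. By Lemma \ref{interior}(b) and \eqref{bush}, bushes that meet $H$ in positive volume appear at rate at least $(a+1)(a+2)/(2w_1^2)$ at points with $w_1>0$, and at infinite rate in $H$. Put $\tilde w=w+2\eps e_1$ and
\[
\phi(w)=\tilde w_1^{\,a+2}\,|\tilde w|^{-(2a+d+2)} .
\]
A direct computation gives $\Delta\phi=(a+1)(a+2)\tilde w_1^{-2}\phi$ on $\{\tilde w_1>0\}$. On $\{w_1\ge0\}$ we have $\phi\le1$ when $|w|=1$, and $\phi\ge c\eps^{-(a+d)}$ when $|w|=\eps$. Optional stopping yields
\begin{equation}\label{half}
\bP_y\big(\tau_\eps<\infty,\ \Leb(\cS_{\tau_\eps}\cap H_\theta)=0\big)\le C\eps^{a+d}\le C\eps^{a+2},
\end{equation}
uniformly in $\theta$ and $|y|=1$.

Fix $\eps_0$ so that $C\eps_0^{a+2}<\eps_0^{a+3/2}$. By Fatou's lemma and compactness of the set of directions, there is $\delta_0=\eps_0^{\,l}$, with $l$ a positive integer, such that
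\begin{equation}\label{almosthalf}
\sup_\theta\,\bP_y\big(\tau_{\eps_0}<\infty,\ \Leb(\cS_{\tau_{\eps_0}}\cap H_\theta\cap B(0,1/\delta_0))\le\delta_0\big)\le\eps_0^{a+3/2}.
\end{equation}
Choose a finite set $\Theta$ of directions such that every $\theta$ has some $\theta'\in\Theta$ with $\Leb((H_{\theta'}\setminus H_\theta)\cap B(0,1/\delta_0))\le\delta_0/2$.

For $m>l$, put $\eps_1=\eps_0^m$ and $\delta=\delta_0\eps_1^d/2$. If $S$ is $\delta$-thin at $(0,1)$, then a single $\theta'\in\Theta$ satisfies
\[
\Leb\big(S\cap H_{\theta'}\cap B(0,\eps_0^i/\delta_0)\big)\le\delta_0\eps_0^{id}\qquad\text{for all }l\le i<m .
\]
Apply \eqref{almosthalf}, after scaling, on each time interval $[\tau_{\eps_0^i},\tau_{\eps_0^{i+1}}]$. The probability in the lemma is at most $\#\Theta\cdot\eps_0^{(m-l)(a+3/2)}$. This is small enough when $m$ is large.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{strict}.}
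It remains to show that $\xi<1+a$. We first prove that, $\N_0$-a.e., the set $F$ of points of $\cR$ at which $U_\infty$ is mostly flat satisfies
\begin{equation}\label{dimF}
\dim F\le d-5/4 .
\end{equation}

Define $\eta>0$ by $(1-\eta)(a+4/3)=a+5/4$, and fix an integer $j_0$. For $|x|\ge\eps_1^{j_0}$ and $n>j_0$, let $E_n(x)$ be the event that $\cR$ hits $\bar B(x,\eps_1^n/2)$ and is $\delta$-thin at $(x,\eps_1^j)$ for at least $(1-\eta)n$ integers $j\in[j_0,n)$. By Lemma \ref{onespine}, Lemma \ref{thin} and the strong Markov property,
\[
\N_0(E_n(x))\le C\eps_1^{-an}\,2^n\Big(\tfrac14\,\eps_1^{\,a+4/3}\Big)^{(1-\eta)n}\le C\eps_1^{5n/4}.
\]

Now let $x'\in F$ with $|x'|\ge2\eps_1^{j_0}$. Suppose that $\cR$ is not $\delta/2$-thin at $(x',\eps_1^j)$. Then $U_\infty$ is not $\delta\eps_1^d/2$-flat at $(x',r)$ for any $r\in[\eps_1^j,\eps_1^{j-1}]$. Hence the integers $j$ for which $\cR$ is $\delta/2$-thin at $(x',\eps_1^j)$ have upper density one.

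If $|x-x'|\le\eps_1^n/2$, then each such $j$ makes $\cR$ $\delta$-thin at $(x,\eps_1^j)$, provided that $n-j$ exceeds a fixed constant. So for infinitely many $n$, the event $E_n(x)$ occurs for all $x$ within $\eps_1^n/2$ of $x'$. Cover a bounded region by $O(\eps_1^{-nd})$ balls of radius $\eps_1^n/2$. The usual first moment bound on Hausdorff measure gives \eqref{dimF}, since $j_0$ and the region are arbitrary.

Suppose now that $\xi\ge1+a$. By Proposition \ref{upper}, $\dim\partial U_\infty\le d-1$ almost everywhere. On the event $\{\inte\cR\ne\emptyset\}$, which has positive measure, Theorem \ref{flat} then gives $\dim F\ge d-1$. This contradicts \eqref{dimF}. \qed

\medskip
In particular, $a<\xi<\infty$ and $D>0$.

\section{Lower bound of the dimension}

\subsection{A separation estimate}

To join paths at successive scales, we need configurations that are well arranged near both ends. Given $0<\delta\le1/200$, define the \emph{collar} of a point $y\ne0$ by
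\[
b(y)=\bar B(y,10\delta|y|).
\]

\begin{definition}
Let $0<|z|\le|y|/100$. A compact set $S$ is \emph{separated from $y$ to $z$} if
\begin{itemize}
\item[\rm(i)] $S\subset b(y)\cup b(z)\cup\{w:|z|<|w|<|y|\}$, and
\item[\rm(ii)] $S\cup b(y)\cup b(z)$ leaves $[|z|,|y|]$ open.
\end{itemize}
\end{definition}

This is a decreasing property of $S$. For $|y|=1$, let
\[
q(\eps,\delta)=\bP_y\big(\tau_\eps<\infty,\ \cS_{\tau_\eps}\text{ is separated from $y$ to }W_{\tau_\eps}\big).
\]

\begin{proposition}\label{separation}
For every $\xi'>\xi$ there are $\delta\le1/200$ and $\eps'\le1/100$ such that $q(\eps',\delta)>(\eps')^{\xi'}$.
\end{proposition}

\begin{proof}
Let $\eps=2^{-n}$, with $n$ large, and let $E$ be the event that defines $\pi(\eps)$. Thus $\bP(E)\ge\eps^\xi$. Fix $0<\eta<1/10$ and put $m=\lfloor\eta n\rfloor$. We will choose constants $M$, $\delta$, $K$ and $L$, in this order. None of them depends on $n$, and $M$ does not depend on $\eta$.

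\medskip\noindent
\textbf{Step 1. Two unlikely events.} A bush born at $y$ is a \emph{plug} if it covers $\bar B(0,|y|/K_0)$. By Lemma \ref{interior}, we can fix $K_0$ so that plugs appear at rate at least $c|y|^{-2}$. Let $\zeta$ be the birth time of the first plug. It is finite almost surely, because $\int_0^\infty|W_t|^{-2}\dd t=\infty$.

Put $\tau=\tau_{K_0\eps}$ and $I=\int_0^\tau|W_t|^{-2}\dd t$. On $E$ we have $\tau<\zeta$. Therefore $\bP(E,\ I>Mn)\le e^{-cMn}$, and we fix $M$ so that this is at most $\eps^{\xi+1}$.

Next consider the event that $E$ occurs and the spine returns to radius $2^{-m}$ between the times $\tau_{2^{2m}\eps}$ and $\tau$. By the strong Markov property, its probability is at most
\[
\pi(2^{2m}\eps)\,\pi(K_02^m\eps)=\eps^{(2-3\eta)\xi+o(1)}=o(\eps^\xi).
\]
We discard both of these events.

\medskip\noindent
\textbf{Step 2. Most scales carry solid balls.} A \emph{traversal at radius $R$} is a time interval $[s,t]$ with $|W_s|=R$, $|W_t|=R/2$, and $R/2<|W|<R$ in between. Let $s'$ be the first time after $s$ at which $|W|=(1-\delta)R$. Call the traversal \emph{good} if
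\[
\bar B(W_{s'},100\delta R)\cup\bar B(W_t,100\delta R)\subset\cS_{[s,t]},
\]
and \emph{bad} otherwise.

L\'evy's modulus of continuity shows that $\int_s^t|W_u-W_s|^{-2}\dd u$ and $\int_s^t|W_u-W_t|^{-2}\dd u$ are infinite for all $s<t$. Condition on the spine and use \eqref{kappa}. We find that both endpoints of any traversal are almost surely interior to $\cS_{[s,t]}$. Hence each traversal is good for all small $\delta$.

Start the spine at radius $1$, and let $\vartheta(\delta)$ be the probability that some bad traversal at radius $1$ ends before $\zeta$. There are finitely many traversals before $\zeta$, so $\vartheta(\delta)\to0$ as $\delta\downarrow0$.

The end of the first bad traversal at a given radius is a stopping time. Given $k$ dyadic radii in decreasing order, the strong Markov property and scaling therefore give the bound $\vartheta(\delta)^k$ for the probability that bad traversals occur at these radii, one after another, before $\zeta$.

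We apply this to two families of $m$ traversals, each of which is ordered in time.
\begin{itemize}
\item \emph{Outer family:} for $R=2^{-i}$ with $1\le i\le m$, the last traversal at radius $R$ before $\tau$.
\item \emph{Inner family:} for $r=2^j\eps$ with $m\le j<2m$, the traversal at radius $2r$ that ends at $\tau_r$.
\end{itemize}
The probability that $E$ occurs and more than half of one family is bad is at most $2^{m+1}\vartheta(\delta)^{m/2}$. We fix $\delta$ so that this is at most $\eps^{\xi+1}$ for large $n$, and discard this event too.

\medskip\noindent
\textbf{Step 3. The middle piece.} Let $K\ge2$ be a constant to be chosen in Step 4, and put
\[
I(\rho)=\int_0^\tau|W_t|^{-2}\,\one_{\{\rho/K\le|W_t|\le K\rho\}}\,\dd t .
\]
The sum of $I(\rho)$ over dyadic $\rho$ is at most $(2\log_2K+1)Mn$. So there is a constant $L$ such that some good outer radius has $I(R)\le L$ and some good inner radius has $I(r)\le L$. There are $m^2$ pairs $(R,r)$. Hence, for some deterministic pair, the event that $E$ occurs with all the above properties has probability at least $\eps^\xi/(2m^2)$.

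On this event, let $s'$ be the time associated with the outer traversal at radius $R$. By Step 1, the last visit to radius $R$ before $\tau$ precedes $\tau_r$. The process on $[s',\tau_r]$ therefore satisfies the following event $E_1$, which we state for a spine started at a point $z_1$ with $|z_1|=(1-\delta)R$.
\begin{itemize}
\item We have $\tau_r<\tau_R$.
\item The integral $\int_0^{\tau_r}|W_t|^{-2}\dd t$ is at most $Mn$. Its parts over $\{|W_t|\le Kr\}$ and over $\{|W_t|\ge R/K\}$ are each at most $L$.
\item The set $\cS_{\tau_r}\cup\bar B(z_1,100\delta R)\cup\bar B(W_{\tau_r},100\delta r)$ leaves $[r/2,2R]$ open.
\end{itemize}
The last property holds because the two balls were contained in $\cS_{\tau_\eps}$, which left $[\eps,1]$ open.

The time $s'$ is not a stopping time. It is, however, one of the stopping times $T_1<T_2<\cdots$ at which the spine completes a passage from radius $R$ to radius $(1-\delta)R$, and it precedes $\zeta$. Between $T_j$ and $T_{j+1}$ a plug is born with conditional probability at least $c(\delta)$. So $\sum_j\bP(T_j<\zeta)\le C$. The strong Markov property at the times $T_j$ gives
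\[
\bP_{z_1}(E_1)\ge c\,m^{-2}\eps^\xi .
\]

\medskip\noindent
\textbf{Step 4. Removing the bushes that go too far.} Let $F$ be the set of bushes whose range is not contained in $\{(1-\delta)r<|w|<(1+\delta)R\}$. Let $F_0\subset F$ be the set of bushes with a tree that covers $\bar B(0,r/2)$. We claim that $K$ can be chosen, depending only on $\eta$ and $\delta$, so that for $r\le|y|\le R$,
\begin{equation}\label{rate}
\Q_y(F\setminus F_0)\le|y|^{-2}\big(\eta+C\one_{\{|y|\le Kr\}}+C\one_{\{|y|\ge R/K\}}\big).
\end{equation}
Indeed, by \eqref{KO}, the bushes that reach radius $(1+\delta)R$ contribute at most $C(\delta R)^{-2}$. The remaining contribution is at most
\[
(1+\beta)\Big[\N_y\big(\cR\cap\bar B(0,(1-\delta)r)\ne\emptyset\big)^\beta-\N_y\big(\bar B(0,r/2)\subset\cR\big)^\beta\Big].
\]
By scaling, this is $|y|^{-2}$ times a bounded function of $r/|y|$. By Lemma \ref{interior}(a), that function tends to $0$ as $r/|y|\to0$. This proves \eqref{rate}.

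Let $E_1'$ be the event that $E_1$ holds after all bushes in $F$ are erased, and let $E_2$ be the event that $E_1$ holds and no bush in $F$ is born before $\tau_r$. Then
\[
E_1\subset E_1'\cap\{\text{no bush in }F_0\},\qquad E_2=E_1'\cap\{\text{no bush in }F\}.
\]
Given the spine, the bushes in $F_0$, those in $F\setminus F_0$, and those outside $F$ are independent Poisson measures. By \eqref{rate} and the bounds on the integrals in $E_1$,
\[
\bP_{z_1}(E_2)\ge e^{-\eta Mn-2CL}\,\bP_{z_1}(E_1).
\]

\medskip\noindent
\textbf{Step 5. Attaching the ends.} Start the spine at a point $y$ with $|y|=(1+2\delta)R$, and require the following three events in succession.
\begin{itemize}
\item The spine reaches radius $(1-\delta)R$ at a point $z_1$, while the spine and its bushes stay in $B(y,5\delta R)$.
\item The event $E_2$ occurs, and the spine ends at a point $z_2$ with $|z_2|=r$.
\item The spine reaches radius $(1-2\delta)r$ at a point $z$, while the spine and its new bushes stay in $B(z_2,4\delta r)$.
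\end{itemize}
The first and third events have positive probabilities that depend only on $\delta$. We have
\[
B(y,5\delta R)\subset b(y)\subset\bar B(z_1,100\delta R),\qquad
B(z_2,4\delta r)\subset b(z)\subset\bar B(z_2,100\delta r).
\]
So the union of the three pieces is separated from $y$ to $z$. With $\eps'=|z|/|y|\le2^{3m}\eps$, we obtain
\[
q(\eps',\delta)\ge c\,m^{-2}\,\eps^\xi e^{-\eta Mn}.
\]
For large $n$ this exceeds $(\eps')^{\xi'}$ whenever $\xi'>(\xi+\eta M/\log2)/(1-3\eta)$. Since $M$ does not depend on $\eta$, the proposition follows.
\end{proof}

\subsection{The second moment}

The next result gives a large piece of boundary that can be reached through a region lying on one side of the root. This extra property is used in Section 6.

\begin{proposition}\label{lower}
Let $0<\alpha<D$. There is $\delta_*\in(0,1/2)$ with the following property. Put $\Omega=\{w\in B(0,5):w_1>\delta_*\}$. Let $\mathcal E$ be the event that $\cR\subset B(0,3)$ and that the component $U'$ of $\Omega\setminus\cR$ containing $4e_1$ satisfies
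\[
\dim(\partial U'\cap\cR\cap\Omega)\ge\alpha .
\]
Then $\N_0(\mathcal E)>0$. Moreover, \eqref{onepoint} holds.
\end{proposition}

\begin{proof}
Choose $\xi'>\xi$ with $\alpha<d+a-\xi'$, and take $\eps$ and $\delta$ from Proposition \ref{separation}. The variable $\cZ^*$ in \eqref{Palm} is finite almost surely. So we can choose $M'$ such that, for $|y|=1$,
\[
q:=\bP_y\big(\tau_\eps<\infty,\ \cS_{\tau_\eps}\text{ is separated from $y$ to }W_{\tau_\eps},\ \cZ^*\le M'\eps^a\big)\ge\eps^{\xi'} .
\]

\medskip\noindent
\textbf{Step 1. Good trees.} Fix a target point $x$. In what follows, collars and separation are defined with $x$ in place of the origin. Consider a tree $\cT$ with root at $y$, and put $r=|y-x|>0$.

We call $\cT$ \emph{$0$-good} if $\cR\subset B(x,r)\cup b(y)$ and $\cR$ hits $\bar B(x,r/2)$. For $n\ge1$, consider the excursions and the exit measure from the exterior of $\bar B(x,\eps r)$. We call $\cT$ \emph{$n$-good} if $\cZ(1)\le M'(\eps r)^a$ and there is an excursion $\cT^i$, called the \emph{heir}, such that
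\begin{itemize}
\item $\cT^i$ is $(n-1)$-good, and
\item $\cR(\cT\setminus\cT^i)$ is separated from $y$ to $z_i$.
\end{itemize}
By induction, every $n$-good tree is $0$-good. The heir hits $\bar B(x,\eps r/2)$ and the rest of the tree does not, so the heir is unique.

Let $h_n$ be the $\N_y$-measure of the $n$-good trees when $r=1$. We have $h_0<\infty$ by \eqref{KO}. Also $h_0>0$, by \eqref{Palm} for the exterior of $\bar B(x,1/2)$ and the remark following that formula. By \eqref{Mecke}, \eqref{Palm} and scaling,
\begin{equation}\label{hn}
h_n=h_0\lambda^n,\qquad\lambda:=q\eps^{-a}\ge\eps^{\xi'-a}.
\end{equation}

Let $G_n(x)$ be the event under $\N_0$ that $\cT$ is $n$-good for $x$, so that $\N_0(G_n(x))=|x|^{-a}h_n$. On this event, let $\cT_0=\cT,\cT_1,\dots,\cT_n$ be the successive heirs. Their roots are at points $y_k$ with $|y_k-x|=r_k=\eps^k|x|$.

By (i), the only parts of $\cR$ in the closed annulus $\{r_k\le|w-x|\le r_{k-1}\}$ are in $\cR(\cT_{k-1}\setminus\cT_k)$ and in the two collars $b(y_{k-1})$ and $b(y_k)$. By (ii), this annulus is therefore crossed by a vacant path that avoids both collars. Each set $\partial B(x,r_k)\setminus b(y_k)$ is vacant, and it is connected because $d\ge2$. Joining the paths along these sets, we see that
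\begin{equation}\label{path}
\text{a vacant path in }\bar B(x,|x|)\setminus b(0)\text{ joins $2x$ to }\partial B(x,r_n).
\end{equation}
Also $\cR\subset B(x,|x|)\cup b(0)$, and $\cR$ hits $B(x,r_n)$. Hence $\bar B(x,r_n)$ meets $\partial U_\infty$. Since $\xi'$ can be taken arbitrarily close to $\xi$, the bound \eqref{hn} and Proposition \ref{upper} prove \eqref{onepoint}.

Now put $\delta_*=\delta^2$, and restrict $x$ to $Q=\bar B(e_1,\delta_*)$. If $w\in\bar B(x,|x|)\setminus b(0)$, then $2w\cdot x\ge|w|^2\ge81\delta^2$, and so $w\in\Omega$. The segment from $2x$ to $4e_1$ is vacant and lies in $\Omega$. By \eqref{path}, on $G_n(x)$ with $n\ge1$,
\begin{equation}\label{near}
\cR\subset B(0,3)\quad\text{and}\quad\bar B(x,r_n)\text{ meets }\partial U'\cap\cR\cap\{w_1\ge1/2\}.
\end{equation}

\medskip\noindent
\textbf{Step 2. Two points.} We claim that, for distinct $x,x'\in Q$,
\begin{equation}\label{two}
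\N_0\big(G_n(x)\cap G_n(x')\big)\le C\lambda^{2n}|x-x'|^{-(\xi'-a)} .
\end{equation}
Let $k\ge1$ be the least integer with $10\eps^k\le|x-x'|$. If $k>n$, then \eqref{two} follows directly from \eqref{hn}.

Suppose that $k\le n$, and put $r=\eps^k|x'|$. Consider the excursions and the exit measure $\cZ$ from the exterior of $\bar B(x',r)$. On $G_n(x')$, the $k$-th heir for $x'$ is one of these excursions, say $\cT^i$. It is $(n-k)$-good for $x'$, and its range lies in $B(x',2r)$. Only the $(k-1)$-th heir for $x'$ reaches the sphere $\partial B(x',r)$, so $\cZ(1)\le M'r^a$.

If $G_n(x)$ also occurs, then it occurs for $\cT\setminus\cT^i$. Indeed, the last heir for $x$ has a vertex in $\bar B(x,r_n/2)$, and this vertex is not in $\cT^i$. Neither it nor any of its ancestors is deleted, so all the heirs for $x$ survive. The remaining conditions in the definition of $G_n(x)$ are preserved when a subtree is deleted. By \eqref{Mecke},
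\[
\N_0\big(G_n(x)\cap G_n(x')\big)\le\N_0\big[\one_{G_n(x)}\,\cZ(1)\,\one_{\{\cZ(1)\le M'r^a\}}\big]\,r^{-a}h_{n-k}\le C\lambda^{2n-k}.
\]
Since $\lambda^{-k}\le\eps^{-k(\xi'-a)}$, this proves \eqref{two}.

\medskip\noindent
\textbf{Step 3. The energy bound.} For $n\ge1$, let $\mu_n(\dd x)=\lambda^{-n}\one_Q(x)\one_{G_n(x)}\,\dd x$. These measures vanish outside the event $\{\cR\not\subset B(0,1/2)\}$, which has finite measure. By \eqref{hn}, $\N_0(\mu_n(1))$ is a positive constant. Since $\alpha+\xi'-a<d$, the bound \eqref{two} gives
\[
\sup_n\,\N_0\Big[\iint|x-x'|^{-\alpha}\mu_n(\dd x)\mu_n(\dd x')\Big]<\infty .
\]
In particular $\mu_n(1)$ is bounded in $L^2$. The Paley--Zygmund and Markov inequalities show that, on an event of positive measure, infinitely many $\mu_n$ have mass at least $c$ and $\alpha$-energy at most $C$. A subsequential limit is a nonzero measure with finite $\alpha$-energy. By \eqref{near}, it is supported on $\partial U'\cap\cR\cap\{w_1\ge1/2\}$. So $\mathcal E$ occurs on this event.
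\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{canonical}}

For $z\notin\cR$, let $U_z$ be the component of $\R^d\setminus\cR$ that contains $z$. Fix $0<\alpha<D$ and $0<r_1<r_0<|z|$, and put
\[
E=\big\{r_1<\operatorname{dist}(z,\cR)<r_0,\ \dim\big(\partial U_z\cap\bar B(z,r_0)\big)<\alpha\big\}.
\]
This event is a Borel condition on the compact set $\cR$; see \cite{MM97} for the measurability of Hausdorff dimension.

\begin{lemma}\label{zeroone}
The event $E$ is null under $\mathbb P_{\delta_0}$ and under $\N_0$.
\end{lemma}

\begin{proof}
For $r\le r_0$, stop the tree or trees on leaving the exterior of $\bar B(z,r)$. Let $\cG_r$ be the resulting $\sigma$-field, $\cR_r$ the stopped range, and $Y_r$ the exit mass. These $\sigma$-fields increase as $r$ decreases.

If $Y_r=0$, then there are no excursions and $\cR$ misses $B(z,r)$. In particular $E\subset\{Y_{r_0}>0\}$. We work under $P=\mathbb P_{\delta_0}$ or $P=\N_0(\,\cdot\mid Y_{r_0}>0)$. In both cases the special Markov property holds at every radius $r\le r_0$.

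\medskip\noindent
\textbf{Step 1.} Let $\mathcal E$, $\Omega$ and $\delta_*$ be as in Proposition \ref{lower}. We claim that there is $c_0>0$ such that, for $r_1\le r\le r_0$,
\begin{equation}\label{chance}
P(E\mid\cG_r)\le1-c_0\qquad\text{on }\{0<Y_r\le(\delta_*r_1/50)^a\}.
\end{equation}

Put $s=Y_r^{1/a}$ and $B'=\bar B(z,r-s\delta_*/2)$. For $y\in\partial B(z,r)$, choose measurably a similarity $f_y$ of ratio $s$ that maps $0$ to $y$ and the direction $e_1$ to the inward normal at $y$. For $w\in\Omega$,
\[
|f_y(w)-z|^2\le r^2-2rs\delta_*+25s^2\le(r-s\delta_*/2)^2 ,
\]
so $f_y(\Omega)\subset B'$.

By \eqref{KO}, the excursions that hit $B'$ have total intensity at most $CY_r(s\delta_*)^{-a}=C'$. Among them are the excursions whose range is the image under $f_y$ of a range in $\mathcal E$, where $y$ is the position of the root. These have total intensity $Y_rs^{-a}\N_0(\mathcal E)=\N_0(\mathcal E)$. So with conditional probability at least $c_0=\N_0(\mathcal E)e^{-C'}$, exactly one excursion hits $B'$, and it is of this type.

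In that case $f_y(U')$ is vacant. So is the segment from $f_y(4e_1)$ to $z$, because the excursion stays in $B(y,3s)$. Hence $f_y(U')\subset U_z$, and $\partial U_z\cap B'$ has dimension at least $\alpha$. This proves \eqref{chance}.

\medskip\noindent
\textbf{Step 2.} Let $0<\eta\le(\delta_*r_1/50)^a$. Let $K$ be a large integer and put $h=(r_0-r_1)/K$. Examine the radii $r_0,r_0-h,\dots,r_1$ in turn. Let $T$ be the first at which $Y_T\le\eta$, with $T=r_1$ if there is none, and put $J=\{Y_T\le\eta\}$. On $E$ we have $Y_{r_1}=0$, so $E\subset J$.

By Lemma \ref{interior}(a), an excursion started on $\partial B(z,r)$ enters $B(z,r-h)$ with intensity at least $A(2h)^{-a}$. Therefore
\begin{equation}\label{nojump}
P(E,\ Y_T=0)\le K\exp\big(-A\eta(2h)^{-a}\big)\longrightarrow0\qquad\text{as }K\to\infty .
\end{equation}
On the other hand, by \eqref{KO}, on $J$ the conditional probability given $\cG_T$ that some excursion moves a distance $\rho$ from its root is at most $C\eta\rho^{-a}$. Hence, on $J$, the Hausdorff distance between $\cR_T$ and $\cR$ tends to $0$ in probability as $\eta\downarrow0$, uniformly in $K$.

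Fix $\eps>0$. Choose a continuous function $g$ from the space of compact sets to $[0,1]$ with $P[\,|g(\cR)-\one_E|\,]<\eps$. Next choose $\eta$ so that $P[\,|g(\cR_T)-g(\cR)|;J]<\eps$ for all $K$. Finally choose $K$ so that the probability in \eqref{nojump} is less than $\eps$. The variable $g(\cR_T)\one_J$ is $\cG_T$-measurable, so \eqref{chance} gives
\[
P(E)\le P\big[g(\cR_T)\one_J\one_E\big]+2\eps
\le(1-c_0)\,P\big[g(\cR_T)\one_J\big]+3\eps
\le(1-c_0)P(E)+5\eps .
\]
Since $\eps$ is arbitrary, $P(E)=0$.
\end{proof}

\noindent\textbf{Proof of Theorems \ref{main} and \ref{canonical}.}
We work outside a null set on which Proposition \ref{upper} fails or $E$ occurs for some rational $\alpha$, $z$, $r_1$ and $r_0$. Let $U$ be a component, and let $O$ be an open set that meets $\partial U$.

The origin is not an isolated point of $\partial U$. Otherwise a small punctured ball around $0$ would meet $U$ and miss $\partial U$. Being connected, it would lie in $U$, which is impossible because $\cR$ is a nondegenerate continuum containing $0$. So there is a point $x\in\partial U\cap O$ with $x\ne0$.

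Choose a rational point $z\in U$ close to $x$, and rational numbers $r_1<\operatorname{dist}(z,\cR)<r_0$ with $\bar B(z,r_0)\subset O\setminus\{0\}$. Lemma \ref{zeroone} gives $\dim(\partial U\cap O)\ge\alpha$ for every rational $\alpha<D$. Proposition \ref{upper} gives the reverse inequality, and also the statement about Minkowski dimension. Formula \eqref{onepoint} was proved in Proposition \ref{lower}. \qed

\medskip
\noindent\textbf{Proof of Corollary \ref{quadratic}.}
The numerical bounds are Theorem \ref{strict} with $\beta=1$. By \cite{HMP20}, almost surely $\dim(\partial\cR\cap O)=d+2-p$ for every open set $O$ that meets $\partial\cR$. There are countably many components, so the union of their boundaries has dimension $D<d+2-p$. This proves the last assertion. If $O$ met only finitely many components, their boundaries would cover $\partial\cR\cap O$, which is a contradiction. \qed

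\end{document}
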